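\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\tM}{\widetilde M}
\newcommand{\tV}{\widetilde V}
\newcommand{\norm}[2]{\left\| #1 \right\|_{#2}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}{Example}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\title[Mixing for negatively curved $C^2$ metrics]{Exponential mixing for negatively curved $C^2$ metrics via Sobolev spaces of small order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the geodesic flow of every $C^2$ metric of negative curvature on a closed manifold is ergodic, and exponentially mixing, for the Liouville measure. No modulus of continuity is imposed on the curvature, so the flow is only $C^1$ and the classical distortion estimates are not available. We show that the unstable Jacobian nevertheless belongs to a Sobolev space of small positive order. Together with complex interpolation, this yields a quadratic inequality for correlations, in any dimension and without pinching.
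\end{abstract}
\maketitle

The ergodicity of geodesic flows in negative curvature, due to Hopf \cite{Ho} for surfaces and to Anosov \cite{An} in general, is one of the founding results of hyperbolic dynamics. The statement makes sense for any $C^2$ metric, since two derivatives suffice to define the curvature and to make the flow Anosov.

The known proofs require more. They compare the unstable Jacobians along two asymptotic orbits, and the resulting series is controlled by a H\"older or Dini modulus of continuity of the curvature. (The account \cite{Br} assumes that the metric is $C^3$. See \cite{DGT} for recent work on hyperbolic systems under a Dini condition.) A $C^2$ metric only generates a $C^1$ flow, and the classical tools fail in the $C^1$ class: stable foliations need not be absolutely continuous \cite{RY}, and expanding maps preserving Lebesgue measure need not be ergodic \cite{Qu}. To our knowledge, it has remained open whether the geodesic flow of a negatively curved $C^2$ metric must be ergodic. This is the geometric case of the classical question of the ergodicity of volume preserving $C^1$ Anosov systems.

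Rates of mixing have been obtained under stronger hypotheses still. After the stretched exponential bounds of Chernov \cite{Ch}, exponential mixing was proved by Dolgopyat \cite{Do} when the stable and unstable foliations are $C^1$, and by Liverani \cite{Li} for $C^4$ contact Anosov flows. Tsujii \cite{Ts} obtained sharper spectral results for $C^3$ contact flows, and Baladi and Liverani \cite{BL} treated piecewise smooth contact flows. In all these works, the derivative of the flow is at least piecewise H\"older.

We show here that two continuous derivatives of the metric are enough, both for ergodicity and for exponential mixing.

The guiding idea comes from the work of Baladi and Gou\"ezel \cite{BG} on piecewise hyperbolic maps. They measure regularity in Sobolev spaces whose order is so small that discontinuous coefficients become admissible. Estimates on these spaces are interpolated from elementary ones, and nonlinear effects are removed by zooming in. We follow this scheme, with the irregularity of the curvature in the role of the discontinuities. (We use the usual spaces $H^{s}$ and $H^{-s}$, not their anisotropic ones.)

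A continuous function need not have any positive Sobolev regularity, so an additional mechanism is needed. It is that the derivative of the flow only depends on \emph{integrals} of the curvature along geodesics, and that such integrals gain a fraction of a derivative in the mean. In flat space, this is the familiar smoothing property of the X-ray transform, dual to the velocity averaging lemmas of \cite{GLPS}. As a result, the unstable Jacobian belongs to some $H^s$ with $s>0$, as does the characteristic function of a smooth domain.

To exploit this, we write each long geodesic as an average of broken geodesics, made of two halves. Correlations at time $2T$ are then expressed through correlations at time $T$, by means of a bilinear form which is bounded on $H^{-s}\times H^{-s}$. This bound relies on a cancellation of Dolgopyat's type \cite{Do}, produced by the contact structure as in \cite{Li}.

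Section~\ref{sec:statements} states the results and Section~\ref{sec:examples} gives examples. Section~\ref{sec:tools} collects classical material. The three main estimates are in Section~\ref{sec:estimates}, and they are assembled in Section~\ref{sec:proof}. Mixing without a rate, which is needed to start the final induction, is proved in Appendix~\ref{sec:mixing}.

\section{Statements}\label{sec:statements}

Notation: $C$ and $c$ denote positive constants, which may change from line to line. Apart from indicated dependences, they depend only on the metric, on Sobolev exponents, and on auxiliary functions fixed once and for all.

\subsection{The setting}
Let $M$ be a closed connected smooth manifold of dimension $m+1\ge2$, with a Riemannian metric of class $C^2$ and negative sectional curvature. After rescaling, the curvatures lie in $[-b^2,-1]$.

Let $\pi:V\to M$ be the unit tangent bundle, with fibres $S_p$. We give it the smooth structure of the bundle of rays. The geodesic flow $\phi_t$ is $C^1$, and preserves the Liouville measure $d\mu=dp\,dv$, where $dp$ is the Riemannian volume and $dv$ is the surface measure on $S_p$. The letter $d$ also denotes the Riemannian distance, on $M$, on $V$ and on their lifts $\tM$, $\tV$ to the universal cover of $M$. Tensors at nearby points are compared by parallel transport.

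For $0\le s\le1$, let $H^s$ be the usual Sobolev space on $V$, based on $L^2$. Let $H^{-s}$ be its dual for the pairing $\int FG\,d\mu$.

\subsection{The main result}

\begin{thm}[Exponential mixing]\label{thm:main}
For every $s\in(0,1]$, there exist $C,\gamma>0$ such that, for all $F,G\in H^s$ and $T\ge0$,
\[
\left|\int F\circ\phi_T\cdot G\,d\mu-\frac1{\mu(V)}\int F\,d\mu\int G\,d\mu\right|
\le Ce^{-\gamma T}\norm{F}{H^s}\norm{G}{H^s}.
\]
\end{thm}

H\"older functions belong to $H^s$ for small $s$, so they are covered by the theorem. By density and by Birkhoff's theorem, we also get:

\begin{cor}
The Liouville measure of a negatively curved $C^2$ metric on a closed connected manifold is ergodic and mixing. In particular, almost every geodesic is equidistributed in $V$.
\end{cor}

\subsection{Regularity of the horospheres}
For $v\in V$, let $R(v)=R(\cdot,v)v$ be the curvature operator on $v^\perp$. Let $U(v)$ be the second fundamental form of the unstable horosphere of $v$. It is a symmetric endomorphism of $v^\perp$, which we extend by $0$ on $v$ when convenient. It is continuous in $v$, satisfies $1\le U\le b$ on $v^\perp$, and solves the Riccati equation
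\begin{equation}\label{eq:riccati}
U'+U^2+R=0
\end{equation}
along each orbit. The function $\psi=\tr U$ is the infinitesimal unstable Jacobian.

\begin{thm}[Sobolev regularity]\label{thm:reg}
There exist $\alpha\in(0,1]$ and a lower semicontinuous function $\Lambda:V\to[1,\infty]$, with $\Lambda(-v)=\Lambda(v)$ and $\int\Lambda\,d\mu<\infty$, such that
\begin{equation}\label{eq:haj}
\|U(v)-U(w)\|\le d(v,w)^\alpha\bigl(\Lambda(v)+\Lambda(w)\bigr)
\end{equation}
for all nearby $v\ne w$. In particular, $U$ belongs to $H^s$ for some $s>0$.
\end{thm}

Pointwise inequalities of this form are a standard description of Sobolev functions \cite{Ha}.

\begin{rmk}
The continuity of $U$ is used in an essential way in \eqref{eq:subpower} below. We make no claim about $C^{1,1}$ metrics, nor about general $C^1$ Anosov flows.
\end{rmk}

\section{Examples}\label{sec:examples}

\begin{ex}
Let $g_0$ be a hyperbolic metric on a closed surface, and let $(x_1,x_2)$ be local isothermal coordinates. Let $\zeta$ be a smooth cutoff in this chart, equal to $1$ near the origin. Put
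\[
g=e^{2u}g_0,\qquad u=\epsilon\,\zeta\sum_{j\ge1}j^{-2}4^{-j}\cos(2^jx_1).
\]
For small $\epsilon>0$, this is a negatively curved $C^2$ metric. Near the origin, up to adding and multiplying by $C^1$ functions, its curvature is $\sum j^{-2}\cos(2^jx_1)$. This function has modulus of continuity at least $c/\log(1/r)$, which is not Dini, and it belongs to no Sobolev space of positive order. Theorems~\ref{thm:main} and~\ref{thm:reg} apply nonetheless.
\end{ex}

\begin{ex}
The characteristic function of a domain with smooth boundary belongs to $H^s$ for $s<1/2$, see \cite{Str}. Hence, for any two such domains in $V$, Theorem~\ref{thm:main} gives
\[
\mu(O_1\cap\phi_{-T}O_2)=\mu(O_1)\mu(O_2)/\mu(V)+O(e^{-\gamma T}).
\]
By Theorem~\ref{thm:reg}, the unstable Jacobian $\psi$ is also an admissible observable.
\end{ex}

\section{Tools of functional analysis and geometry}\label{sec:tools}

\subsection{Sobolev spaces and interpolation}
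We use the following classical facts on closed manifolds (see e.g.~\cite{Tr}).
\begin{itemize}
\item The complex interpolation spaces are $[H^{s_0},H^{s_1}]_\theta=H^{(1-\theta)s_0+\theta s_1}$.
\item The inclusion $H^s\subset H^{s'}$ is compact if $s>s'$.
\item If $0\le s<\alpha\le 1$, then $\norm{ak}{H^s}\le C\norm{a}{C^\alpha}\norm{k}{H^s}$.
\end{itemize}
The flow is $C^1$ and preserves $\mu$. By interpolation and duality, composition with $\phi_t$ is therefore bounded on $H^s$ for $|s|\le1$, uniformly for bounded $t$. Finally, $H^{2s}(V\times V)$ embeds in the Hilbert tensor product $H^s\otimes H^s$, so that
\begin{equation}\label{eq:tensor}
\left|\iint k(v,v')a_1(v)a_2(v')\,d\mu\,d\mu\right|
\le C\norm{k}{H^{2s}}\norm{a_1}{H^{-s}}\norm{a_2}{H^{-s}}.
\end{equation}

\begin{lem}\label{lem:criterion}
Let $O$ be an open subset of a closed manifold. Let $k\in L^4(O)$, let $\Gamma\ge0$ satisfy $\Gamma^{1/4}\in L^1(O)$, and let $\beta\in(0,1]$. Assume that, for almost every pair of nearby points,
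\[
|k(y)-k(\tilde y)|\le C\bigl(1+|k(y)|+|k(\tilde y)|\bigr)
\min\bigl(1,\,d(y,\tilde y)^\beta(\Gamma(y)+\Gamma(\tilde y))\bigr).
\]
Then $k\in H^s_{loc}(O)$ for $s<\beta/16$.
\end{lem}
\begin{proof}
By the Cauchy--Schwarz inequality and $\min(1,x)^4\le x^{1/4}$, the mean of $|k(y)-k(\tilde y)|^2$ over pairs at distance at most $\delta$ is $O(\delta^{\beta/8})$. The characterization of $H^s$ by differences gives the result.
\end{proof}

\subsection{Jacobi fields}
The geometric facts below are usually stated for smooth metrics \cite{BH,HI}. They only use the bounds on the curvature and its continuity, and they hold for $C^2$ metrics with the same proofs. Indeed, the differential of $\phi_t$ still solves the Jacobi equation, and $\tM$ is $\mathrm{CAT}(-1)$, as one sees by approximating the metric in the $C^2$ topology.

The Lipschitz constant of $\phi_t$ is at most $Ce^{C|t|}$. The Busemann function of a point $\xi\in\partial\tM$ is $C^2$. Its gradient is the unit vector $v$ pointing away from $\xi$, and its Hessian is $U(v)$.

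Let $\lambda$ be the measure on the space of oriented geodesics $\ell$ of $\tM$ defined by $d\mu=d\lambda\,dt$. Let $\Theta$ be the volume density in polar coordinates, so that $dy=\Theta(x,y)\,dt\,dv$ for $y=\pi\phi_tv$, $v\in S_x$. Writing $x=\ell(t_1)$ and $y=\ell(t_2)$ with $t_1<t_2$, we get Santal\'o's formula
\begin{equation}\label{eq:santalo}
dx\,dy=\Theta(x,y)\,d\lambda(\ell)\,dt_1\,dt_2 .
\end{equation}
In particular, $\Theta$ is symmetric. Set $D(v)=U(v)+U(-v)$, acting on $v^\perp$.

\begin{lem}\label{lem:theta}
Uniformly in $v$ and $T\ge1$,
\[
\log\Theta(\pi v,\pi\phi_Tv)=\int_0^T\psi(\phi_tv)\,dt-\log\det D(v)+O(e^{-2T}).
\]
\end{lem}
\begin{proof}
Let $Y$ solve $Y'=UY$ with $Y(0)=I$, so that $\|Y(t)Y(t')^{-1}\|\le e^{t-t'}$ for $t\le t'$. The Jacobi tensor with initial data $(0,I)$ is $Y(t)\int_0^t(Y^*Y)^{-1}$, and $\Theta$ is its determinant.

Let $N=\int_0^\infty(Y^*Y)^{-1}$. The Jacobi tensor $Y(t)\int_t^\infty(Y^*Y)^{-1}$ is bounded for $t\ge0$, and has initial data $(N,U(v)N-I)$. Hence $U(v)N-I=-U(-v)N$, that is, $N=D(v)^{-1}$. Since $\det Y(T)=\exp\int_0^T\psi$, the lemma follows.
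\end{proof}

\subsection{Broken geodesics}\label{sub:broken}
A \emph{configuration} is a triple $(\ell,p,p')$, where $\ell$ is an oriented geodesic of $\tM$, $d(p,\ell)\le1$ and $d(p,p')\le1$. Let $\xi$ and $\eta$ be the backward and forward endpoints of $\ell$. Let $z$ be the unit tangent vector of $\ell$ at the point nearest to $p$. Then $p=\exp n$ with $n\perp z$, and
\begin{equation}\label{eq:fermi}
d\lambda\,dp=J\,d\mu(z)\,dn,\qquad C^{-1}\le J\le C,\qquad J=1+O(|n|).
\end{equation}

For $T\ge10$, let $y$ be the point where $\ell$ leaves the ball $B(p,T)$, and let $x$ be the point where it enters $B(p',T)$. Define $v_T\in S_p$, $v'_T\in S_{p'}$, and two unit tangent vectors $z_T^\pm$ of $\ell$, by
\[
\pi\phi_Tv_T=\pi\phi_Tz_T^+=y,\qquad \pi\phi_{-T}v'_T=\pi\phi_{-T}z_T^-=x .
\]
Then $z_T^+=\phi_{\Delta_T}z_T^-$, where $\Delta_T=d(x,y)-d(x,p')-d(p,y)$.

As $T\to\infty$, these objects converge uniformly. We denote their limits by $v,v',z^\pm,\Delta$, and regard this as the case $T=\infty$. Thus $v$ points to $\eta$ and $v'$ points away from $\xi$. The limit defining $\Delta=\Delta(\ell,p,p')$ exists for all $p,p'\in\tM$.

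We use four standard properties, valid uniformly for $10\le T\le\infty$. They follow from comparison with the hyperbolic plane and from the definitions.

\begin{itemize}
\item[(G1)] If $d(p,\ell)\le r$ and $d(p,p')\le r$, then $|\Delta_T|\le Cr$, and $z,z_T^\pm,v_T,v'_T$ are within $Cr$ of each other. For $0\le t\le T$,
\[
d(\phi_tv_T,\phi_tz_T^+)+d(\phi_{-t}v'_T,\phi_{-t}z_T^-)\le Cre^{-t}.
\]
\item[(G2)] Conversely, there is $r_0>0$ such that any pair of vectors at distance $r\le r_0$ equals $(v_T,v'_T)$ for a unique configuration, and this configuration has $d(p,\ell)\le Cr$. We take $r_0$ smaller than the injectivity radius of $M$.
\item[(G3)] The vectors $z^\pm$ and the number $\Delta$ are H\"older functions of $(v,v')$. If $w$ is a unit tangent vector of $\ell$ near $p$, the time $\tau$ such that $w=\phi_\tau z^+$ is a H\"older function of $(w,p)$.
\item[(G4)] The difference $\Delta(\ell,p,p')-\Delta(\ell,q,q')$ is the sum of a function of $(\eta,p,q)$ and a function of $(\xi,p',q')$.
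\end{itemize}
For (G3), note that the corresponding functions at finite $T$ are $Ce^{CT}$-Lipschitz, and converge at rate $e^{-T}$. The functions in (G4) are Busemann cocycles. Once Theorem~\ref{thm:reg} is proved, we decrease $\alpha$ so that it is also a H\"older exponent in (G3).

\section{Towards a quadratic inequality for correlations}\label{sec:estimates}

\subsection{Averaging the curvature along geodesics}
The first estimate zooms in to a scale at which geodesics are straight lines.

\begin{lem}\label{lem:xray}
Let $h$ be a continuous function with compact support in a chart of $M$. Let $h_\epsilon$ be its convolution, in this chart, with a standard mollifier at scale $\epsilon$. There is $C_h$ such that, for all small $\epsilon$ and all $\tau\in[0,1]$,
\[
\int_V\left|\int_0^\tau(h-h_\epsilon)(\pi\phi_tv)\,dt\right|d\mu(v)\le C_h\,\epsilon^{1/6}.
\]
\end{lem}
\begin{proof}
By summing over $\delta=2^{-j}\epsilon$, it suffices to prove the bound $C\delta^{1/6}$ for $u=h_{\delta/2}-h_\delta$. This function is bounded and $C/\delta$-Lipschitz, and $|\hat u(\zeta)|^2\le C\delta|\zeta|\,|\hat h(\zeta)|^2$.

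Let $L=\delta^{2/3}$, and let $w$ range over a fixed ball of $\R^{m+1}$. By Plancherel's theorem,
\begin{align*}
\iint\left|\frac1L\int_0^Lu(x+tw)\,dt\right|^2dx\,dw
&\le C\int|\hat u(\zeta)|^2\int\min\bigl(1,|L\zeta\cdot w|^{-2}\bigr)\,dw\,d\zeta\\
&\le C\int\frac{|\hat u(\zeta)|^2}{L|\zeta|}\,d\zeta\le C\delta^{1/3}.
\end{align*}
The support is bounded, so the $L^1$ norm of this average is $O(\delta^{1/6})$.

For $t\le L$, the geodesic with initial data $(x,w)$ stays within $CL^2$ of $x+tw$. Replacing the line by this geodesic changes the average by at most $CL^2/\delta=C\delta^{1/3}$.

Now restrict to $w=\theta v$, with $v\in V$ and $\theta\in[1,2]$. On this set, $dx\,dw$ is comparable to $d\mu\,d\theta$. Hence there is $\theta$ such that $L'=\theta L$ satisfies
\[
\int_V\left|\int_0^{L'}u(\pi\phi_tv)\,dt\right|d\mu\le CL'\delta^{1/6}.
\]
Cut $[0,\tau]$ into intervals of length $L'$ and a remainder, which contributes $O(L')$. The invariance of $\mu$ gives the result.
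\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reg}]
Using a partition of unity, write $R(v)$ as a finite sum $\sum h^i(\pi v)R_i(v)$. Here $h^i$ is as in Lemma~\ref{lem:xray}, and $R_i(v)$ is a symmetric endomorphism of $v^\perp$ which is Lipschitz in $v$. Put $R_\epsilon=\sum h^i_\epsilon R_i$. For small $\epsilon$, we have $-4b^2\le R_\epsilon\le-1/4$.

Let $T=\log(1/\epsilon)$. Along the orbit of $v$ (for the original flow), solve \eqref{eq:riccati} with $R_\epsilon$ in place of $R$, starting from the identity at time $-T$. By comparison, the solution $X(t)$ stays between $1/2$ and $2b$. Set $U_\epsilon(v)=X(0)$. Since $R_\epsilon$ is $C/\epsilon$-Lipschitz, Gronwall's lemma shows that $U_\epsilon$ is $\epsilon^{-K}$-Lipschitz for some fixed $K$.

In a parallel frame, $E=U-X$ satisfies $E'+UE+EX=R_\epsilon-R$. Define $A_1$, $A_2$ by $A_1'=A_1U$, $A_2'=XA_2$ and $A_1(0)=A_2(0)=I$. Then
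\[
U(v)-U_\epsilon(v)=(A_1EA_2)(-T)+\int_{-T}^0A_1(t)\,(R_\epsilon-R)(\phi_tv)\,A_2(t)\,dt .
\]
For $t\le0$, we have $\|A_1(t)\|\le e^{t}$ and $\|A_2(t)\|\le1$. So the first term is $O(\epsilon)$. In the integral, each function $(h_\epsilon^i-h^i)(\pi\phi_tv)$ is multiplied by a matrix which is $O(e^t)$, together with its derivative in $t$. Integrating by parts on unit intervals, and using Lemma~\ref{lem:xray} and the invariance of $\mu$, we get
\[
\int\|U-U_\epsilon\|\,d\mu\le C\epsilon^{1/6}.
\]

Summing over all large $j$, define
\[
\Lambda(v)=C+C\sum_j2^{j/12}\bigl(\|U-U_{2^{-j}}\|(v)+\|U-U_{2^{-j}}\|(-v)\bigr).
\]
This function is even, lower semicontinuous and integrable. Given nearby $v$ and $w$, choose $j$ with $2^{-j}$ comparable to $d(v,w)^{1/(2K)}$. Then
\[
\|U(v)-U(w)\|\le Cd(v,w)^{1/2}+2^{-j/12}(\Lambda(v)+\Lambda(w)).
\]
This gives \eqref{eq:haj}, after enlarging the constants in $\Lambda$. The last assertion follows from Lemma~\ref{lem:criterion}.
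\end{proof}

Since $U$ is bounded, \eqref{eq:haj} holds up to a constant for all $v$ and $w$. The same is true for $\psi$ and for $\log\det D$.

\subsection{The density of broken geodesics}
We consider two families of configurations, modulo deck transformations:
\begin{itemize}
\item the set $\CC^*$ of all configurations, with the measure $Q^*=d\lambda\,dp\,dp'$;
\item for $0<r\le1$, the set $\CC_r$ of those with $p'=p$ and $d(p,\ell)\le r$, with the measure $Q_r=r^{-m}d\lambda\,dp$.
\end{itemize}
Let $Q$ be any of these measures. By \eqref{eq:fermi}, the image of $Q$ under $z$ is at most $C\mu$.

Put $\bar\Lambda(v)=\int_\R e^{-\alpha|t|/2}\Lambda(\phi_tv)\,dt$. This function is integrable and lower semicontinuous, and $\bar\Lambda\circ\phi_t\le e^{\alpha|t|/2}\bar\Lambda$. For $10\le T\le\infty$, set
\[
Y_T=(\Lambda+\bar\Lambda)(v_T)+(\Lambda+\bar\Lambda)(v'_T),\qquad
\Gamma_T=\bar\Lambda(z)+Y_T,\qquad \Gamma=\Gamma_\infty .
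\]
Define also
\begin{equation}\label{eq:LT}
\begin{split}
L_T={}&-\log\det D(v_T)-\int_0^{\Delta_T}\psi(\phi_tz_T^-)\,dt\\
&+\int_0^T\bigl[\psi(\phi_tv_T)-\psi(\phi_tz_T^+)\bigr]dt
+\int_{-T}^0\bigl[\psi(\phi_tv'_T)-\psi(\phi_tz_T^-)\bigr]dt .
\end{split}
\end{equation}
By (G1) and \eqref{eq:haj}, for any $N\ge0$,
\begin{equation}\label{eq:tail}
\text{the times $|t|\ge N$ contribute at most $Ce^{-\alpha N/2}\,\Gamma_T$ to the last line of \eqref{eq:LT}.}
\end{equation}
Hence $W=\exp L_\infty$ is well defined wherever $\Gamma<\infty$.

\begin{prop}\label{prop:density}
The following properties hold, with constants independent of $r$.
\begin{enumerate}
\item $\int\Gamma^{1/2}\,dQ\le C$, and $\int W^q\,dQ\le C_q$ for every $q\in\R$.
\item On the set of pairs with $d(v,v')<r_0$, we have
\[
d\lambda\,dp\,dp'=W\,d\mu(v)\,d\mu(v').
\]
On the set of such pairs with $p=p'$, we have $d\lambda\,dp=W\,dp\,dv\,dv'$.
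\item On $\CC_r$, we have $|\log(W\det D(v))|\le Cr^\alpha\Gamma$.
\item On $\{d(v,v')<r_0\}\subset V\times V$, the function $W$ belongs to $L^4$, and to $H_{loc}^{2s_0}$ for some $s_0\in(0,\alpha/2)$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{First step: finite times.} Fix $p$, $p'$ and $T<\infty$. Compare \eqref{eq:santalo} with polar coordinates for $y$ around $p$ and for $x$ around $p'$. This shows that the injective map $\ell\mapsto(v_T,v'_T)$ satisfies
\begin{equation}\label{eq:WT}
d\lambda=W_T\,dv_T\,dv'_T,\qquad
W_T=\cos\theta_x\cos\theta_y\,\frac{\Theta(x,p')\,\Theta(p,y)}{\Theta(x,y)} .
\end{equation}
Here $\theta_x$ and $\theta_y$ are the angles between $\ell$ and the radii at $x$ and $y$, and they are $O(e^{-T})$.

Apply Lemma~\ref{lem:theta} to the three densities. The two determinants evaluated at $x$ cancel in the limit, since $D$ is uniformly continuous. We obtain
\[
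\log W_T=L_T+o(1)\qquad\text{uniformly as }T\to\infty .
\]

\emph{Second step: moments.} Apply \eqref{eq:tail} with $N=(2/\alpha)\log\Gamma_T$. Since $\psi$ is uniformly continuous, (G1) shows that the times $|t|\le N$ contribute $o(N)$ to \eqref{eq:LT}. Hence, for every $\epsilon>0$,
\begin{equation}\label{eq:subpower}
W_T^{\pm1}\le C_\epsilon\Gamma_T^{\epsilon},\qquad W^{\pm1}\le C_\epsilon\Gamma^{\epsilon}.
\end{equation}

By \eqref{eq:WT} and (G1), the images of $W_T^{-1}Q$ under $v_T$ and under $v'_T$ are at most $C\mu$. (For $Q_r$, the factor $r^{-m}$ is compensated by the constraint $d(v_T,v'_T)\le Cr$.) Therefore
\[
\int Y_TW_T^{-1}\,dQ\le C,\qquad\int\bar\Lambda(z)\,dQ\le C .
\]
Where $Y_T\le\bar\Lambda(z)$, we have $\Gamma_T^{1/2}\le\Gamma_T\le2\bar\Lambda(z)$. Elsewhere, \eqref{eq:subpower} gives $W_T\le CY_T^{1/2}$, so that $\Gamma_T^{1/2}\le CY_TW_T^{-1}$. It follows that $\int\Gamma_T^{1/2}\,dQ\le C$, uniformly in $T$.

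By lower semicontinuity and Fatou's lemma, the same bound holds for $\Gamma$. Together with \eqref{eq:subpower}, this proves (1). It also bounds $W_T^{-1}$ in $L^2(Q)$.

\emph{Third step: the limit.} If the integrals in \eqref{eq:LT} are restricted to $|t|\le N$, the resulting expression converges uniformly as $T\to\infty$. By \eqref{eq:tail} and the second step, $W_T\to W$ in measure. Hence $W_T^{-1}\to W^{-1}$ in $L^1(Q)$.

Let $\Phi$ be continuous, with compact support in $\{d(v,v')<r_0\}$. By (G2) and \eqref{eq:WT},
\[
\int\Phi(v_T,v'_T)\,W_T^{-1}\,dQ^*=\iint\Phi\,d\mu\,d\mu .
\]
Letting $T\to\infty$ proves the first identity in (2), since $W$ is a function of $(v,v')$. The second identity is obtained in the same way from $Q_1$.

Property (3) follows directly from \eqref{eq:LT}, (G1) and \eqref{eq:haj}.

\emph{Fourth step: regularity.} Consider two pairs at small distance $\delta$, and mark with a tilde the objects attached to the second one. By (G3), the vectors $v,v',z^\pm$ and the number $\Delta$ differ by $O(\delta^\alpha)$ between the two pairs. Choose $N=c\log(1/\delta)$, with $c$ so small that the corresponding orbits stay within $C\delta^{\alpha/2}e^{-N}$ of each other for $|t|\le N$.

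In \eqref{eq:LT}, compare each term with $|t|\le N$ to its counterpart by \eqref{eq:haj}, and bound the other terms by \eqref{eq:tail}. For some $\beta>0$, this gives
\[
|\log W-\log\tilde W|\le C\delta^\beta(\Gamma+\tilde\Gamma).
\]
By (1), (2) and the Cauchy--Schwarz inequality, $W^4$ and $\Gamma^{1/4}$ are integrable for $d\mu\,d\mu=W^{-1}dQ^*$. Lemma~\ref{lem:criterion} now gives (4).
\end{proof}

\subsection{An oscillatory integral}
In the next statement, $\ell$ is the geodesic through $z$, and $\xi,\eta$ are its endpoints. We zoom in to a scale slightly larger than $|\omega|^{-1/2}$, at which the phase is quadratic outside a set of small measure.

\begin{prop}\label{prop:osc}
Let $o\in\tM$. Let $a_1,a_2$ be Borel functions on $\partial\tM$, bounded by $1$. Let $A$ be a function on $\tV$, supported in $\pi^{-1}B(o,1)$, with $\norm{A}{C^\alpha}\le1$. Then, for all $\omega\in\R$,
\[
\left|\int a_1(\eta)\,a_2(\xi)\,A(z)\,e^{i\omega\Delta(\ell,o,o)}\,d\mu(z)\right|
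\le C(1+|\omega|)^{-\alpha/48}.
\]
\end{prop}

\begin{proof}
Call this integral $I$. We may assume that $|\omega|$ is large. Define $r$ and $\Omega$ by
\[
\Omega=|\omega|r^2=r^{-\alpha/8}.
\]
Then $r\le|\omega|^{-1/3}$, so it suffices to prove $|I|\le Cr^{\alpha/16}$.

\emph{First step: change of variables.} Fix a smooth function $\kappa\ge0$, vanishing on $[1,\infty)$, with $\int_{\R^m}\kappa(|n|^2)\,dn=1$. Insert in $I$ the factor $1=\int_{z^\perp}r^{-m}\kappa(|n|^2/r^2)\,dn$, and put $p=p'=\exp n$.

Replacing $A(z)$ by $A(v)$, and $d\mu\,dn$ by $d\lambda\,dp$, costs $O(r^\alpha)$ by (G1) and \eqref{eq:fermi}. By (G4), for fixed $p$, the phase $\Delta(\ell,o,o)$ differs from $\Delta=\Delta(\ell,p,p)$ by a function of $v$ plus a function of $v'$. Proposition~\ref{prop:density}(2) therefore gives
\begin{equation}\label{eq:I}
I=\int_{B(o,2)}\iint_{S_p\times S_p}\tilde a_1(v)\,\tilde a_2(v')\,
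r^{-m}\kappa\Bigl(\frac{|n|^2}{r^2}\Bigr)e^{i\omega\Delta}\,W\,dv\,dv'\,dp+O(r^\alpha),
\end{equation}
for some Borel functions $\tilde a_1,\tilde a_2$ on $\tV$, bounded by $1$.

All the pairs considered from now on satisfy $d(v,v')\le Cr$. By (G2), they come from $\CC_{r'}$ with $r'=Cr$. The ball $B(o,2)$ meets a bounded number of fundamental domains, so errors may be estimated with $Q_{r'}$.

\emph{Second step: the quadratic model.} Fix $\ell$, and consider $\Phi(q)=-\Delta(\ell,q,q)$. Up to a constant, this is the sum of the Busemann functions of $\xi$ and $\eta$. Write $v(q)$ and $v'(q)$ for the vectors of the configuration $(\ell,q,q)$. Then
\[
\nabla\Phi(q)=v'(q)-v(q),\qquad\Hess\Phi(q)=U(v'(q))+U(-v(q)).
\]
Both $\Phi$ and $\nabla\Phi$ vanish on $\ell$. For $0\le\theta\le1$, let $q_\theta=\exp(\theta n)$, and put
\[
E=r+\int_0^1\|\Hess\Phi(q_\theta)-D(v)\|\,d\theta .
\]
By \eqref{eq:haj}, the integrand is at most
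\[
C\min\bigl(1,\,r^\alpha(\Gamma(\ell,p,p)+\Gamma(\ell,q_\theta,q_\theta))\bigr).
\]
By \eqref{eq:fermi}, the image of $Q_{r'}$ under $(\ell,p)\mapsto(\ell,q_\theta)$ is at most $CQ_{\theta r'}$. Since $\min(1,x)\le x^{1/2}$, Proposition~\ref{prop:density}(1) gives
\begin{equation}\label{eq:E}
\int E\,dQ_{r'}\le Cr^{\alpha/2}.
\end{equation}

Let $u$ be the orthogonal projection of $v'$ on $v^\perp$. Transport $n$ to $p$ along $q_\theta$. Its component along $v$ is then $O(r^2)$. Taylor's formula for $\Phi$ along $q_\theta$ gives
\begin{equation}\label{eq:taylor}
n=D(v)^{-1}u+O(rE),\qquad
\Delta=-\tfrac12\langle D(v)^{-1}u,u\rangle+O(r^2E).
\end{equation}
For a symmetric matrix $2\le D\le2b$, define
\[
K_D(u)=\frac{r^{-m}}{\det D}\,\kappa\Bigl(\frac{|D^{-1}u|^2}{r^2}\Bigr)
\exp\Bigl(-\frac{i\omega}2\langle D^{-1}u,u\rangle\Bigr).
\]
We replace the kernel $r^{-m}\kappa\, e^{i\omega\Delta}W$ in \eqref{eq:I} by $K_{D(v)}(u)$, with $v'$ restricted to the hemisphere centred at $v$. By \eqref{eq:taylor}, the error is at most
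\[
C\Omega\int E\,dQ_{r'}+C\int\bigl|1-(W\det D(v))^{-1}\bigr|\,dQ_{r'}.
\]
We have $|1-x^{-1}|\le(1+x^{-1})\min(1,|\log x|)$. By the Cauchy--Schwarz inequality and Proposition~\ref{prop:density}(1) and (3), the last integral is $O(r^{\alpha/4})$. With \eqref{eq:E}, the total error is $O(\Omega r^{\alpha/4})$.

\emph{Third step: freezing the coefficients.} Fix $p$ such that $\Lambda$ is integrable on $S_p$. Partition $S_p$ into $O(r^{-m})$ cells, of diameter $O(r)$ and of measure comparable to $r^m$. In each cell, choose a point $v_0$ where $\Lambda$ does not exceed its mean over the cell.

For $v$ in this cell and $v'$ within $Cr$ of $v$, let $x,x'$ be the projections of $v,v'$ on $v_0^\perp$. Then $u=x'-x+O(r^2)$. The function $K_D(u)$ is $Cr^{-m}\Omega$-Lipschitz in $(D,u/r)$, so \eqref{eq:haj} gives
\[
|K_{D(v)}(u)-K_{D(v_0)}(x'-x)|\le Cr^{-m}\,\Omega\,r^\alpha\bigl(\Lambda(v)+\Lambda(v_0)\bigr).
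\]
Summed over the cells, the integral of this error is at most $C\Omega r^\alpha\int_{S_p}\Lambda\,dv$. After integration in $p$, this is $O(\Omega r^\alpha)$.

For each cell, it remains to bound the pairing of two bounded functions, supported in a ball of radius $Cr$ of $\R^m$, through the convolution kernel $K_{D(v_0)}$. This kernel is a product of two factors. The Fourier transform of the first (the bump function) has $L^1$ norm $O(r^{-m})$. The Fourier transform of the second (the imaginary Gaussian) has constant modulus $O(|\omega|^{-m/2})$. Hence $\|\widehat K_{D(v_0)}\|_{L^\infty}\le C\Omega^{-m/2}$. By Plancherel's theorem, each cell contributes at most $Cr^m\Omega^{-m/2}$.

Altogether, $|I|\le C(\Omega^{-m/2}+\Omega r^{\alpha/4})\le Cr^{\alpha/16}$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

It suffices to prove Theorem~\ref{thm:main} for small $s>0$. The proof has four steps:
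\begin{enumerate}
\item constructing a bilinear form $B$ which glues two half geodesics;
\item estimating $B$ at a fixed frequency in the flow direction;
\item deducing that $B$ is bounded on $H^{-s}\times H^{-s}$;
\item deriving and iterating a quadratic inequality.
\end{enumerate}

\emph{First step.} Fix a small $r_1>0$. For $w\in\tV$, let $\chi(w,p)$ be the function $\max(0,r_1-d(\pi w,p))$, divided by its integral in $p$. It is Lipschitz. On triples $(w,p,p')$ modulo deck transformations, consider the measure
\[
d\PP=\chi(w,p)\,\chi(w,p')\,d\mu(w)\,dp\,dp'.
\]
Its image under $w$ is $\mu$.

The geodesic $\ell$ through $w$ and the points $p,p'$ form a configuration. If $r_1$ is small enough, it satisfies $d(v,v')\le r_0/2$. Define $\tau$ by
\[
w=\phi_\tau z^+=\phi_{\tau+\Delta}z^- .
\]
By Proposition~\ref{prop:density}(2),
\begin{equation}\label{eq:law}
d\PP=W\,\chi(\phi_\tau z^+,p)\,\chi(\phi_\tau z^+,p')\,d\mu(v)\,d\mu(v')\,d\tau .
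\end{equation}

Fix a smooth function $\rho\ge0$ with compact support and integral $1$. For bounded Borel functions $f_1,f_2$ on $V$, set
\[
B(f_1,f_2)=\iint\rho(t)\,f_1(\phi_{t+\tau}v)\,f_2(\phi_{t+\tau+\Delta}v')\,d\PP\,dt .
\]
Since $\mu$ is invariant, we also have
\begin{equation}\label{eq:straight}
\int f_1f_2\,d\mu=\iint\rho(t)\,f_1(\phi_tw)\,f_2(\phi_tw)\,d\PP\,dt .
\end{equation}
By (G1), the point $\phi_tw$ is forward asymptotic to $\phi_{t+\tau}v$, and backward asymptotic to $\phi_{t+\tau+\Delta}v'$. By \eqref{eq:law}, the laws of these three points are absolutely continuous with respect to $\mu$.

\emph{Second step.} For $\omega,\sigma\in\R$, let
\[
B_{\omega,\sigma}(a_1,a_2)=\int a_1(v)\,a_2(v')\,e^{i\omega\Delta+i\sigma\tau}\,d\PP .
\]
We claim that, for all small $s>0$,
\begin{equation}\label{eq:fixed}
|B_{\omega,\sigma}(a_1,a_2)|\le C(1+|\sigma|)\norm{a_1}{H^{-s}}\norm{a_2}{H^{-s}},
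\end{equation}
uniformly in $\omega$. This is interpolated from three estimates.

By \eqref{eq:law} and (G3), the kernel of $B_{\omega,\sigma}$ is the product of $W$ and a bounded function supported in $\{d(v,v')\le r_0/2\}$. This function has $C^\alpha$ norm $O(1+|\omega|)$. By Proposition~\ref{prop:density}(4) and \eqref{eq:tensor},
\begin{align}
|B_{\omega,\sigma}(a_1,a_2)|&\le C\norm{a_1}{L^{4/3}}\norm{a_2}{L^{4/3}},\label{eq:one}\\
|B_{\omega,\sigma}(a_1,a_2)|&\le C(1+|\omega|)\norm{a_1}{H^{-s_0}}\norm{a_2}{H^{-s_0}}.\label{eq:two}
\end{align}

Next, fix $p$ and $p'$. Then $a_1(v)$ is a function of $\eta$, and $a_2(v')$ is a function of $\xi$. By (G4), the phase $\Delta$ differs from $\Delta(\ell,p,p)$ by a sum of functions of one endpoint each. By (G3), the amplitude $A(w)=\chi(w,p)\chi(w,p')e^{i\sigma\tau}$ has $C^\alpha$ norm $O(1+|\sigma|)$. Apply Proposition~\ref{prop:osc} with $o=p$ to the integral in $w$, and then integrate in $(p,p')$. This gives
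\begin{equation}\label{eq:three}
|B_{\omega,\sigma}(a_1,a_2)|\le C(1+|\sigma|)(1+|\omega|)^{-\alpha/48}\norm{a_1}{L^\infty}\norm{a_2}{L^\infty}.
\end{equation}

By the Riesz--Thorin theorem, \eqref{eq:one} and \eqref{eq:three} bound the norm of $B_{\omega,\sigma}$ on $L^2\times L^2$ by $C(1+|\sigma|)(1+|\omega|)^{-\alpha/144}$. Interpolate once more, between this bound and \eqref{eq:two}. The norm on $H^{-\theta s_0}\times H^{-\theta s_0}$ is then at most
\[
C(1+|\sigma|)(1+|\omega|)^{\theta-(1-\theta)\alpha/144}.
\]
For small $\theta$, the exponent is negative. This proves \eqref{eq:fixed}.

\emph{Third step.} We prove that
\begin{equation}\label{eq:B}
|B(f_1,f_2)|\le C\norm{f_1}{H^{-s}}\norm{f_2}{H^{-s}}.
\end{equation}
By dominated convergence and the absolute continuity noted in the first step, we may assume that $f_1$ and $f_2$ are $C^1$.

Let $\chi_1$ be a smooth compactly supported function, equal to $1$ at all the times $t+\tau$ and $t+\tau+\Delta$ which occur in the definition of $B$. Write
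\[
\chi_1(t)\,f_j\circ\phi_t=\int\hat f_j(\omega)\,e^{i\omega t}\,d\omega ,
\]
where $\hat f_j(\omega)$ is a function on $V$. Plancherel's theorem in the Hilbert space $H^{-s}$ gives
\[
\int\|\hat f_j(\omega)\|_{H^{-s}}^2\,d\omega\le C\norm{f_j}{H^{-s}}^2 .
\]
Put $\check\rho(\sigma)=\int\rho(t)e^{i\sigma t}\,dt$. Substituting in the definition of $B$, we find
\[
B(f_1,f_2)=\iint\check\rho(\sigma)\,B_{\omega,\sigma}\bigl(\hat f_1(\sigma-\omega),\hat f_2(\omega)\bigr)\,d\omega\,d\sigma .
\]
The function $\check\rho$ decays rapidly. Hence \eqref{eq:B} follows from \eqref{eq:fixed} and the Cauchy--Schwarz inequality in $\omega$.

\emph{Fourth step.} Let $\varrho(T)$ be the supremum of $|\int F\circ\phi_T\cdot G\,d\mu|$ over all $F,G$ with zero integral in the unit ball of $H^s$. This is a bounded function of $T$, and we must show that it decays exponentially. If $F$ has zero integral, duality gives
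\begin{equation}\label{eq:dual}
\norm{F\circ\phi_{\pm T}}{H^{-s}}\le C\varrho(T)\norm{F}{H^s}.
\end{equation}

Take $F$ and $G$ as in the definition of $\varrho$. Mollify them at scale $1/N$, and subtract the means. This gives functions $F_N$, $G_N$ with zero integral and
\[
\norm{F_N}{H^s}\le C,\qquad\norm{F-F_N}{L^2}\le CN^{-s},\qquad\norm{F_N}{C^1}\le CN^{2m+1},
\]
and likewise for $G_N$. Put $f_1=F_N\circ\phi_T$ and $f_2=G_N\circ\phi_{-T}$. Comparing the definition of $B$ with \eqref{eq:straight}, and using (G1), we get
\[
\int F\circ\phi_{2T}\cdot G\,d\mu=B(f_1,f_2)+O(N^{-s})+O(N^{4m+2}e^{-T}).
\]
Choose $N=e^{T/(8m+4)}$, and use \eqref{eq:B} and \eqref{eq:dual}. We obtain constants $K\ge2$ and $\gamma_0>0$ such that
\begin{equation}\label{eq:quadratic}
\varrho(2T)\le K\varrho(T)^2+Ke^{-\gamma_0T}\qquad\text{for all }T\ge0 .
\end{equation}

The map $\phi_1$ is mixing, by Proposition~\ref{prop:mixing} below, whose proof only uses the first three steps. The unit ball of $H^s$ is compact in $L^2$, so $\varrho(T)\to0$ along the integers. Composition with $\phi_t$ is uniformly bounded on $H^s$ for $0\le t\le1$, so $\varrho(T)\to0$ along the reals.

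Let $X(T)=K\varrho(T)+Ke^{-\gamma_0T/4}$. By \eqref{eq:quadratic}, we have $X(2T)\le X(T)^2$ as soon as $e^{-\gamma_0T/2}\le1/2$. Choose $T_0$ satisfying this condition and such that $X\le1/2$ on $[T_0,2T_0]$. By induction, $X\le2^{-2^k}$ on $[2^kT_0,2^{k+1}T_0]$ for all $k\ge0$. Hence $X(T)\le2^{-T/(2T_0)}$ for $T\ge T_0$, and Theorem~\ref{thm:main} is proved. \qed

\appendix

\section{Mixing}\label{sec:mixing}

Call a Borel function on $V$ \emph{doubly invariant} if, outside a set of measure zero, it takes equal values at any two points whose forward orbits under $\phi_1$ are asymptotic, and at any two points whose backward orbits are asymptotic.

We use Coud\`ene's version \cite{Co} of Hopf's argument, which builds on \cite{Ba}: \emph{an invertible probability preserving transformation of a metric space is mixing if every doubly invariant $L^2$ function is almost everywhere constant.} This statement requires no smoothness.

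\begin{prop}\label{prop:mixing}
The map $\phi_1$ is mixing for the normalized Liouville measure.
\end{prop}
\begin{proof}
Composing with a bounded injective function, we see that it suffices to consider the space $\II$ of bounded doubly invariant functions, modulo null sets. Let $f\in\II$. By the first step of Section~\ref{sec:proof},
\begin{equation}\label{eq:hopf}
f(\phi_{t+\tau}v)=f(\phi_tw)=f(\phi_{t+\tau+\Delta}v')
\end{equation}
almost everywhere for $\rho(t)\,dt\,d\PP$. Together with \eqref{eq:straight} and \eqref{eq:B}, this gives
\[
\norm{f}{L^2}^2=B(f,\bar f)\le C\norm{f}{H^{-s}}^2 .
\]
The inclusion $L^2\subset H^{-s}$ is compact, so $\II$ has finite dimension.

The space $\II$ is an algebra, which contains the constants and is closed under conjugation. It is therefore spanned by the characteristic functions of the atoms of a finite partition. The flow preserves $\II$, so it permutes these atoms. As it acts continuously on $L^2$, it fixes each of them. Hence every $f\in\II$ is invariant under the flow.

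Now \eqref{eq:hopf} reduces to $f(v)=f(v')$ for $\PP$-almost every pair. Since $W>0$ almost everywhere, \eqref{eq:law} shows that this equality holds for $\mu\times\mu$-almost every pair in a neighbourhood of the diagonal. The manifold $V$ is connected, so $f$ is constant.
\end{proof}

\begin{thebibliography}{99}

\bibitem{An} D. V. Anosov, \textit{Geodesic flows on closed Riemannian manifolds of negative curvature,} Trudy Mat. Inst. Steklov {\bf 90} (1967).

\bibitem{Ba} M. Babillot, \textit{On the mixing property for hyperbolic systems,} Israel J. Math. {\bf 129} (2002) 61--76.

\bibitem{BG} V. Baladi and S. Gou\"ezel, \textit{Good Banach spaces for piecewise hyperbolic maps via interpolation,} Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire {\bf 26} (2009) 1453--1481.

\bibitem{BL} V. Baladi and C. Liverani, \textit{Exponential decay of correlations for piecewise cone hyperbolic contact flows,} Comm. Math. Phys. {\bf 314} (2012) 689--773.

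\bibitem{BH} M. Bridson and A. Haefliger, \textit{Metric spaces of non-positive curvature,} Springer, Berlin (1999).

\bibitem{Br} M. Brin, \textit{Ergodicity of the geodesic flow,} appendix to W. Ballmann, Lectures on spaces of nonpositive curvature, Birkh\"auser, Basel (1995).

\bibitem{Ch} N. Chernov, \textit{Markov approximations and decay of correlations for Anosov flows,} Ann. of Math. {\bf 147} (1998) 269--324.

\bibitem{Co} Y. Coud\`ene, \textit{On invariant distributions and mixing,} Ergodic Theory Dynam. Systems {\bf 27} (2007) 109--112.

\bibitem{DGT} N. Ding, S. Gan and Y. Tong, \textit{SRB measures for $C^{1+\mathrm{Dini}}$ diffeomorphisms,} arXiv:2607.13530 (2026).

\bibitem{Do} D. Dolgopyat, \textit{On decay of correlations in Anosov flows,} Ann. of Math. {\bf 147} (1998) 357--390.

\bibitem{GLPS} F. Golse, P.-L. Lions, B. Perthame and R. Sentis, \textit{Regularity of the moments of the solution of a transport equation,} J. Funct. Anal. {\bf 76} (1988) 110--125.

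\bibitem{Ha} P. Haj{\l}asz, \textit{Sobolev spaces on an arbitrary metric space,} Potential Anal. {\bf 5} (1996) 403--415.

\bibitem{HI} E. Heintze and H.-C. Im Hof, \textit{Geometry of horospheres,} J. Differential Geom. {\bf 12} (1977) 481--491.

\bibitem{Ho} E. Hopf, \textit{Statistik der geod\"atischen Linien in Mannigfaltigkeiten negativer Kr\"ummung,} Ber. Verh. S\"achs. Akad. Wiss. Leipzig {\bf 91} (1939) 261--304.

\bibitem{Li} C. Liverani, \textit{On contact Anosov flows,} Ann. of Math. {\bf 159} (2004) 1275--1312.

\bibitem{Qu} A. Quas, \textit{Non-ergodicity for $C^1$ expanding maps and $g$-measures,} Ergodic Theory Dynam. Systems {\bf 16} (1996) 531--543.

\bibitem{RY} C. Robinson and L.-S. Young, \textit{Nonabsolutely continuous foliations for an Anosov diffeomorphism,} Invent. Math. {\bf 61} (1980) 159--176.

\bibitem{Str} R. Strichartz, \textit{Multipliers on fractional Sobolev spaces,} J. Math. Mech. {\bf 16} (1967) 1031--1060.

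\bibitem{Tr} H. Triebel, \textit{Theory of function spaces II,} Birkh\"auser, Basel (1992).

\bibitem{Ts} M. Tsujii, \textit{Quasi-compactness of transfer operators for contact Anosov flows,} Nonlinearity {\bf 23} (2010) 1495--1545.

\end{thebibliography}

\end{document}
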